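\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,stmaryrd}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathbb I}
\newcommand{\one}{\mathbf 1}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
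\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}
\allowdisplaybreaks

\begin{document}

\title[Dilute suspensions of deformable particles]{Derivation of a viscoelastic law for dilute suspensions of deformable particles at fixed volume fraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ incompressible Kelvin--Voigt balls that move and undergo large deformations in a three-dimensional Stokes flow. We prove that, to first order in the volume fraction $\phi$, the suspension obeys the nonlinear viscoelastic law going back to Roscoe and Goddard--Miller. The estimate is uniform in $N$ and holds on any bounded time interval, for flows of any strength. It only requires that few particles have a close neighbor initially. For random positions the error is $O(\phi^{6/5})$ as $N\to\infty$. The result applies to every dissipative solution, and we show that such solutions exist globally. The proof is a relative energy argument, based on a stability estimate for Eshelby's solution under rough deformations.
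\end{abstract}

\maketitle

\section{Introduction}

\subsection{Model description}
This article concerns the large-scale flow of a viscous liquid that carries many soft particles, such as cells or microgel beads. Initially the particles are disjoint balls $B_i=B(x_i,r)\subset\R^3$, $i=1,\dots,N$. We set
\[
\Omega:=\bigcup_{i=1}^NB_i,\qquad \phi:=|\Omega|=\tfrac{4\pi}3Nr^3\le1 .
\]
We think of the particles as spread over a region of unit size and call $\phi$ the volume fraction. The motion of the solid is a map $X(t,\cdot):\Omega\to\R^3$. At time $t$ the solid occupies $\Omega^t=X(t,\Omega)$, and the interface is $\Gamma^t=\partial\Omega^t$.

The liquid is Newtonian with viscosity $1$. The solid is a Kelvin--Voigt material with viscosity $\lambda>0$ and stored energy $W$. With $\nabla^su$ the symmetric gradient of the velocity $u$, the Cauchy stress is
\[
\mathbb T=\begin{cases}
-p\I+2\nabla^su&\text{in }\R^3\setminus\overline{\Omega^t},\\
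-p\I+2\lambda\nabla^su+\Sigma(\nabla X)\circ X^{-1}&\text{in }\Omega^t,
\end{cases}
\qquad \Sigma(F):=DW(F)F^\top .
\]
Both phases are incompressible and inertia is neglected. Given $T>0$ and an ambient flow $u_0$, we put $f:=-\Delta u_0$ and consider
\begin{equation}\label{micro}
\begin{aligned}
-\Div\mathbb T=f,\quad \Div u&=0&&\text{in }\R^3\setminus\Gamma^t,\\
\llbracket u\rrbracket=0,\quad\llbracket\mathbb T\rrbracket n&=0&&\text{on }\Gamma^t,\\
\partial_tX=u(t,X),\quad X(0,a)&=a&&\text{for }a\in\Omega,\\
u-u_0&\to0&&\text{as }|x|\to\infty .
\end{aligned}
\end{equation}
Here $\llbracket\cdot\rrbracket$ is the jump across $\Gamma^t$ and $n$ is the normal. The following assumptions hold throughout.

\begin{assumption}\label{assW}
The function $W\in C^\infty(\R^{3\times3};[0,\infty))$ satisfies:
\begin{itemize}
\item[(H1)] $W(QF)=W(F)$ for all $Q\in SO(3)$, so that $\Sigma(F)$ is symmetric;
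\item[(H2)] $D^2W$ is bounded and uniformly positive definite, and $D^2\Sigma$ is bounded.
\end{itemize}
\end{assumption}

\begin{assumption}\label{assU}
The field $u_0$ is continuous on $[0,T]\times\R^3$ and divergence free. Its spatial derivatives of orders $1,2,3$ are continuous and bounded.
\end{assumption}

The model case is the neo-Hookean energy $W(F)=\frac G2|F|^2$, $G>0$, in a shear or extensional flow of arbitrary strength.

A single ball in a linear flow deforms into an ellipsoid, whose deformation gradient solves an explicit ordinary differential equation. If each particle of a dilute suspension behaves in this way, then the suspension is a viscoelastic fluid, described by system \eqref{macro} below. Our aim is to derive this system from \eqref{micro}.

\subsection{Previous work}
Fr\"ohlich and Sack \cite{FS} extended Einstein's viscosity formula \cite{Ein} to slightly deformed elastic spheres and found a linear viscoelastic law. Nonlinear laws for Kelvin--Voigt spheres were obtained in 1967 by Goddard and Miller \cite{GM} for small deformations and by Roscoe \cite{Ros} for finite steady deformations. The time-dependent law at finite strain was developed in \cite{GHP,AP,SSN}. All these works pass from one particle to the suspension formally.

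For rigid particles at given positions, Einstein's formula is a theorem; see \cite{HM,NS,HW}, and \cite{GVH,DG} for weak separation assumptions. For moving rigid particles, H\"ofer and Schubert \cite{HS} justified Einstein's correction for spheres, and Duerinckx \cite{Due} derived a Doi-type model for non-spherical particles. These two papers are the closest to ours. Both assume a minimal distance of order $N^{-1/3}$ between the particles, and both assume that $\phi\log N$ is small. They therefore cover neither the limit $N\to\infty$ at fixed $\phi$ nor random configurations with close pairs. A viscoelastic stress of Brownian origin is derived in \cite{HLM} for rigid particles with fixed centers.

For deformable solids, memory effects were derived from linearized periodic models in \cite{SP}, and recently for small elastic particles by Casado-D\'iaz and Hormigo-Molina \cite{CH}. In those works the interface is fixed. Panchenko \cite{Pan} treats moving interfaces with an Eulerian Hooke law, in a setting that excludes particle flows. For existence results on a finite-strain solid in a viscous fluid we refer to \cite{CS,BKS}.

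We know of no earlier derivation of the dilute law for moving particles at finite strain. The one given here needs neither a minimal distance nor a relation between $\phi$ and $N$.

\subsection{Technical discussions}
Each particle induces a strain rate of size $r^3|x|^{-3}$ at distance $|x|$. Summing these pointwise costs a factor $\log N$. At fixed $\phi$ we thus have no uniform Lipschitz bound for $u$, and we cannot rule out that some particles collide or lose their regularity. We work instead with dissipative solutions, in the spirit of \cite{Kal}, and use only mean square estimates, through the relative energy method \cite{Daf}. Three difficulties arise.

First, the velocity gradient jumps across the interface. Displacing an ellipsoid by $\delta$ changes its velocity field by $\delta^{1/2}$ in $H^1$, which is too much for Gronwall's lemma. A related difficulty was overcome by Fischer and Hensel \cite{FH} for two fluids, by adapting the comparison field to the weak interface. Our comparison field $V$ is generated by the predicted stresses placed on the \emph{actual} particles. Proposition \ref{prop:rough} shows that $\nabla V$ is bounded and has the value predicted by Eshelby \cite{Esh} in the particles, up to an $L^2$ error that is linear in the $H^1$ distance from ellipsoids. As in \cite{FJM}, Lipschitz truncation reduces this to the case of bi-Lipschitz deformations.

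Secondly, $V$ is not Lipschitz, while the quadratic part of the stress is only a measure. We pair the two by an argument of Bourgain \cite{Bou}, see Lemma \ref{lem:bourgain}.

Thirdly, most particles must be shown to stay apart. We attach to each particle a marker that is transported by a mollified velocity. Since the flow preserves volume, most markers can be chosen to see little dissipation, see Lemma \ref{lem:sep}. The remaining particles enter the estimates only through their volume.

\subsection{Structure of the paper}
Section \ref{sec:pre} collects notation and tools. Section \ref{sec:main} gives the weak formulation, the effective system and the main results. The stationary linear problems are analyzed in Section \ref{sec:lin}, and the error estimates are proved in Section \ref{sec:nonlin}. The appendices contain the existence proofs for the microscopic and the effective system.

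\section{Preliminaries}\label{sec:pre}

\subsection{Notations}
We write $(\nabla v)_{jk}=\partial_kv_j$. For matrices, $M^s$ is the symmetric part, $M:M'=\tr(M^\top M')$ and $|M|^2=M:M$. The operators $\Div$ and $\curl$ act on rows. The scalar product and norm of $L^2(\R^3)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. The norm of $L^2(\Omega)$ is $\|\cdot\|_\Omega$, and $\|\cdot\|_{\cM}$ is the total variation norm of a measure on $\R^3$. By $\psi_\ell$ we denote an even standard mollifier supported in $B(0,\ell)$. We set
\[
\beta:=2(\lambda-1),\quad\lambda_*:=\min\{1,\lambda\},\quad k_0:=\sup|\nabla u_0|,\quad\omega(s):=s\log(\mathrm e+1/s).
\]
The function $\omega$ is increasing and concave, and $\omega(s)\ge s$.

Constants $c,C>0$ may depend on $T,\lambda,W,u_0$, and on the density $\rho_0$ and the radius $b$ where these occur. They never depend on $N$, $r$, the positions $x_i$ or the solution considered.

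For matrices $H,F$ let
\begin{align*}
W(H|F)&:=W(H)-W(F)-DW(F):(H-F),\\
\Sigma(H|F)&:=\Sigma(H)-\Sigma(F)-D\Sigma(F)[H-F].
\end{align*}
By (H2) we can fix a constant $c_0$ such that
\begin{equation}\label{growth}
\begin{gathered}
c|H-F|^2\le W(H|F)\le C|H-F|^2,\qquad|\Sigma(H|F)|\le c_0W(H|F),\\
|F|^2+|\Sigma(F)|\le C(1+W(F)).
\end{gathered}
\end{equation}

\subsection{Function spaces and properties}
Let $\cV:=\{v\in L^6(\R^3)^3:\nabla v\in L^2,\ \Div v=0\}$, with norm $\|\nabla v\|$. The space $C^\infty_{c,\sigma}$ of divergence free test fields is dense in $\cV$, and $\|\nabla v\|^2=2\|\nabla^sv\|^2$ on $\cV$. The orthogonal projection $\cP$ of $L^2(\R^3)^{3\times3}$ onto $\nabla\cV$ is the Fourier multiplier with symbol
\[
\mathsf p(\xi)M=\big((\I-\nu\otimes\nu)M\nu\big)\otimes\nu,\qquad\nu=\xi/|\xi| .
\]
It annihilates fields of the form $q\I$ and $\curl U$. Moreover, $\|\nabla v-\cP\nabla v\|=\|\Div v\|$ for $v\in H^1(\R^3)^3$.

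Let $\cK$ be the kernel with $\nabla(\cK*m)=-\cP m$. It is a derivative of the Oseen tensor, so it is smooth away from $0$ and homogeneous of degree $-2$. For $b>0$,
\begin{equation}\label{kernel}
\|\cK*m\|_{L^1(B(0,b))}\le C\|m\|_\cM,\qquad
\|\cK(\cdot-x)-\cK(\cdot-y)\|_{L^1(B(0,b))}\le C\omega(|x-y|).
\end{equation}
The second bound follows by splitting the integral at distance $2|x-y|$ from $x$. If $w\in\cV$ and a finite measure $m$ satisfy $\langle\nabla w,\nabla v\rangle+\int\nabla v:\mathrm dm=0$ for all $v\in C^\infty_{c,\sigma}$, then mollification shows that $w=\cK*m$.

We call $X:\Omega\to\R^3$ \emph{admissible} if $|X^{-1}(E)|\le|E|$ for all Borel sets $E$. The push-forward of $g\in L^1(\Omega)$ is defined by $\int(X_\#g)v\dd x=\int_\Omega g\,v\circ X\dd a$. For admissible $X$ and $1\le p\le\infty$,
\[
\|v\circ X\|_{L^p(\Omega)}\le\|v\|_{L^p(\R^3)},\qquad\|X_\#g\|_{L^p(\R^3)}\le\|g\|_{L^p(\Omega)} .
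\]
In particular,
\begin{equation}\label{coerc}
\|\nabla v\|^2+\beta\|\nabla^sv\circ X\|_\Omega^2\ge\lambda_*\|\nabla v\|^2\qquad\text{for }v\in\cV .
\end{equation}
If in addition $X\in H^1(\Omega)$, then mollifying $v\in\cV$ shows that
\begin{equation}\label{chain}
v\circ X\in W^{1,1}(\Omega),\qquad\nabla(v\circ X)=(\nabla v\circ X)\nabla X .
\end{equation}

We use the following form of Lipschitz truncation, see \cite{AF,DMS}.

\begin{lemma}\label{lem:trunc}
Let $B\subset\R^3$ be a ball, $Y\in H^1_0(B)^3$ and $\kappa>0$. There is $Y'\in W^{1,\infty}_0(B)^3$ with $\|\nabla Y'\|_{L^\infty}\le\kappa$ and
\[
\kappa^2|\{Y\ne Y'\}|+\|\nabla Y'\|_{L^2(B)}^2\le C\|\nabla Y\|_{L^2(B)}^2,
\]
where $C$ is an absolute constant.
\end{lemma}

The next lemma is a form of Bourgain's result on Calder\'on--Zygmund projections \cite{Bou}. We include his argument.

\begin{lemma}\label{lem:bourgain}
Let $g$ be a finite matrix-valued measure such that $g[v]:=\int\nabla v:\mathrm dg$, $v\in C^\infty_{c,\sigma}$, extends to a bounded functional on $\cV$, with norm $\|g\|_{\cV'}$. Let $V\in\cV$ and $\nabla V=M+S$ with $M\in L^\infty$, $S\in L^2$. Then
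\[
|g[V]|\le C\big(\|g\|_\cM\|M\|_{L^\infty}+\|g\|_{\cV'}\|S\|\big).
\]
\end{lemma}

\begin{proof}
Put $s_1=\|g\|_\cM$ and $s_2=\|g\|_{\cV'}$, which we may assume positive. There is $k\in\nabla\cV$ with $g[v]=\langle k,\nabla v\rangle$ and $\|k\|=s_2$. The function $g_\ell=g*\psi_\ell\in L^1\cap L^2$ satisfies $\|g_\ell\|_{L^1}\le s_1$ and $\cP g_\ell=k*\psi_\ell$.

The Calder\'on--Zygmund decomposition at height $s_2^2/s_1$, see \cite[Ch.~II]{Ste}, gives $g_\ell=g^0+g^1$ and a set $O$ (the union of the dilated cubes) with
\[
\|g^0\|_{L^1}\le s_1,\quad\|g^0\|\le Cs_2,\quad|O|\le Cs_1^2/s_2^2,\quad\|\cP g^1\|_{L^1(\R^3\setminus O)}\le Cs_1 .
\]
As $\cP g^1=k*\psi_\ell-\cP g^0$, we have $\|\cP g^1\|\le Cs_2$, and hence $\|\cP g^1\|_{L^1(O)}\le Cs_1$. Thus $\tilde g:=g^0+\cP g^1$ satisfies $\|\tilde g\|_{L^1}\le Cs_1$, $\|\tilde g\|\le Cs_2$ and $\cP\tilde g=k*\psi_\ell$. Therefore
\[
|\langle k*\psi_\ell,\nabla V\rangle|=|\langle\tilde g,\nabla V\rangle|\le Cs_1\|M\|_{L^\infty}+Cs_2\|S\| ,
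\]
and we let $\ell\to0$.
\end{proof}

\section{Reformulation and main results}\label{sec:main}

\subsection{System in Lagrangian coordinates}
We write $u=u_0+w$ and pull the integrals over the solid back to $\Omega$. Testing \eqref{micro} with $v\in C^\infty_{c,\sigma}$ and with $w$ leads to the following notion.

\begin{definition}\label{def:sol}
A \emph{dissipative solution} of \eqref{micro} consists of
\[
w\in L^2(0,T;\cV),\qquad X\in C([0,T];L^2(\Omega)^3)\cap L^\infty(0,T;H^1(\Omega)^3),
\]
a function $0\le\cD\in L^\infty(0,T)$, and a weakly-$*$ measurable family of matrix-valued measures $\mu(t)$ with $\|\mu(t)\|_\cM\le c_0\cD(t)$, such that the following hold with $u=u_0+w$.
\begin{itemize}
\item[(i)] For every $t$, the map $X(t)$ is admissible and $X(t,a)=a+\int_0^tu(s,X(s,a))\dd s$.
\item[(ii)] For a.e.\ $t$ and all $v\in C^\infty_{c,\sigma}$,
\begin{equation}\label{weak}
\langle\nabla w,\nabla v\rangle+\int_\Omega\big(\Sigma(\nabla X)+\beta\nabla^su\circ X\big):\nabla v\circ X\dd a+\int\nabla v:\mathrm d\mu=0 .
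\end{equation}
\item[(iii)] For a.e.\ $t$, the energy $\cE:=\int_\Omega W(\nabla X)\dd a+\cD$ satisfies
\begin{multline}\label{energy}
\cE(t)+\int_0^t\Big(\|\nabla w\|^2+\beta\int_\Omega(\nabla^su:\nabla w)\circ X\dd a\Big)\dd s\\
\le\phi W(\I)+\int_0^t\Big(\int_\Omega\Sigma(\nabla X):\nabla u_0\circ X\dd a+c_0k_0\cD\Big)\dd s .
\end{multline}
\end{itemize}
\end{definition}

Classical solutions with $w\in L^2(0,T;\cV)$ are dissipative solutions with $\cD=0$ and $\mu=0$.

\begin{theorem}\label{thm:exist}
For every $T>0$ and every family of disjoint balls $B_i$ there is a dissipative solution.
\end{theorem}

\subsection{The effective system and error estimates}
For $F\in SL(3)$ we define the Eshelby tensor
\[
P(F):=\fint_{\mathbb S^2}\mathsf p(F^{-\top}\nu)\dd\nu .
\]
For a traceless matrix $A$, the matrices $\mathsf L=\mathsf L(F,A)$ and $\mathsf T=\mathsf T(F,A)$ are defined by the linear system
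\begin{equation}\label{law}
\mathsf L=A-P(F)\mathsf T,\qquad\mathsf T=\Sigma(F)+\beta\mathsf L^s ,
\end{equation}
which is uniquely solvable by Lemma \ref{lem:law}. They are the velocity gradient and the excess stress in an isolated particle with deformation gradient $F$ in the flow $x\mapsto Ax$. The effective system reads
\begin{equation}\label{macro}
\begin{aligned}
-\Delta\bar u+\nabla\bar p&=f+\phi\Div\big(\rho\,\mathsf T(\bar F,\nabla\bar u)\big),&\Div\bar u&=0,\\
\partial_t\rho+\bar u\cdot\nabla\rho&=0,&\rho|_{t=0}&=\rho_0,\\
\partial_t\bar F+\bar u\cdot\nabla\bar F&=\mathsf L(\bar F,\nabla\bar u)\bar F,&\bar F|_{t=0}&=\I .
\end{aligned}
\end{equation}
Here $\rho_0\in C^2_c(\R^3)$ is a given probability density.

\begin{proposition}\label{prop:macro}
There is $\phi_0>0$ such that for $\phi\le\phi_0$ the system \eqref{macro} has a unique solution on $[0,T]$ for which $\bar w:=\bar u-u_0$ belongs to $C([0,T];\cV)$ and $\sup_t(\|\nabla\bar w\|+\|\nabla\bar w\|_{C^{1,1/2}})\le1$.
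\end{proposition}

We measure the initial clustering by
\[
\eta(R):=\frac1N\#\{i:|x_i-x_j|<Rr\text{ for some }j\ne i\},\qquad
\eps:=\inf_{R\ge1}\big(\eta(R)+R^{-2}\big)+\phi^{2/3}.
\]
Let $\Phi_0$ be the flow of $u_0$ and $A^0(t,x):=\nabla u_0(t,\Phi_0(t,x))$. Let $F^0$ solve
\[
\partial_tF^0=\mathsf L(F^0,A^0)F^0,\qquad F^0(0,x)=\I,
\]
and put $L^0:=\mathsf L(F^0,A^0)$ and $\tau^0:=\mathsf T(F^0,A^0)$. We denote by $A,F,L,\tau$ the functions on $[0,T]\times\Omega$ that equal $A^0,F^0,L^0,\tau^0$ evaluated at $(t,x_i)$ for $a\in B_i$.

The first estimate says that, in mean square, the particles are the predicted ellipsoids.

\begin{theorem}\label{thm:micro}
Every dissipative solution satisfies, with $V:=\cK*(X_\#\tau)$,
\[
\esssup_{t\in(0,T)}\big(\|\nabla X-F\|_\Omega^2+\cD\big)+\int_0^T\big(\|\nabla u\circ X-L\|_\Omega^2+\|\nabla(w-V)\|^2\big)\dd t\le C\phi\,\eps .
\]
\end{theorem}

Let $d$ be the $1$-Wasserstein distance between $\frac1N\sum_i\delta_{x_i}$ and $\rho_0\dd x$. Our main result is the following.

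\begin{theorem}\label{thm:main}
Let $\phi\le\phi_0$, let $\bar u$ be given by Proposition \ref{prop:macro}, and let $\bar\Phi$ be its flow. Put
\[
\Delta_N:=\phi\big(\eps^{1/2}+\omega(\phi^{1/3}+d)\big).
\]
Then every dissipative solution satisfies, for every $b>0$,
\begin{equation}\label{mainvel}
\|u-\bar u\|_{L^2(0,T;L^1(B(0,b)))}\le C\Delta_N ,
\end{equation}
and
\begin{equation}\label{maintraj}
\sup_{t\in[0,T]}\fint_\Omega\log\Big(1+\frac{|X(t,a)-\bar\Phi(t,a)|}{\Delta_N+d+r}\Big)\dd a\le C .
\end{equation}
\end{theorem}

The viscoelastic term in \eqref{macro} has size $\phi$. The error $\Delta_N$ is $o(\phi)$ whenever $\phi\to0$, $d\to0$ and $\eta(R)\to0$ for each fixed $R$, with no relation between $\phi$ and $N$. If also $d+r=o(\phi)$, then \eqref{maintraj} shows that all but a vanishing fraction of the solid follows the effective trajectories up to $o(\phi)$.

\begin{corollary}\label{cor:random}
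Assume $\phi\le\phi_0$ and $16\phi\|\rho_0\|_{L^\infty}\le1$. Draw $x_1,\dots,x_N$ successively from $\rho_0$, repeating a draw whenever the new ball overlaps an earlier one. Then
\[
\mathbb E\,\Delta_N\le C\phi\big(\phi^{1/5}+\omega(N^{-1/3})\big).
\]
\end{corollary}

\begin{remark}
For the neo-Hookean energy one can linearize \eqref{law} at $F=\I$, where $P(\I)$ acts on traceless symmetric matrices as the factor $1/5$. For $\tau'=\mathsf T-G\I$ this gives the linear law
\[
\tau'+\frac{2\lambda+3}{2G}\,\dot\tau'=5A^s+\frac{5(\lambda-1)}G\,\dot A^s .
\]
In steady flow, $\tau'=5A^s$ corresponds to Einstein's viscosity $1+\frac52\phi\rho$.
\end{remark}

\begin{remark}
We do not claim that the exponents are optimal. For well-separated rigid particles with $\phi\log N$ small, \cite{HS,Due} reach order $\phi^2$ up to logarithms. Our proof needs $\lambda>0$, and it does not show that dissipative solutions are unique in general.
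\end{remark}

\section{Analysis of the linear systems}\label{sec:lin}

\subsection{A single ellipsoid}

\begin{lemma}\label{lem:law}
System \eqref{law} has a unique solution. It depends smoothly on $(F,A)$, and $\tr\mathsf L=0$. If $A(t)$ is traceless and $|A(t)|\le k$, then the solution of $\dot F=\mathsf L(F,A(t))F$, $F(0)=\I$, exists on $[0,T]$. It stays in a compact set $K\subset SL(3)$ that depends only on $k,T,\lambda,W$.
\end{lemma}

\begin{proof}
Let $\tau$ be symmetric and $|\nu|=1$. Then $\mathsf p(\nu)\tau=z\otimes\nu$ with $z\perp\nu$. This matrix is traceless, and
\[
\tau:\mathsf p(\nu)\tau=|\mathsf p(\nu)\tau|^2=2|(\mathsf p(\nu)\tau)^s|^2 .
\]
By Jensen's inequality, $H:=-P(F)\tau$ satisfies $-\tau:H\ge\max\{|H|^2,2|H^s|^2\}$. If $\tau=\sigma+\beta H^s$, it follows that
\begin{equation}\label{mono}
-\sigma:H=-\tau:H+\beta|H^s|^2\ge\lambda_*|H|^2 .
\end{equation}
Taking $\sigma=0$ shows that $H\mapsto H+\beta P(F)H^s$ is injective. So \eqref{law} has a unique solution, which is smooth in $(F,A)$ and satisfies $\tr\mathsf L=0$.

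Now take $\sigma=\Sigma(F)+\beta A^s$ and $H=\mathsf L-A$. Then \eqref{mono} gives
\[
\Sigma(F):H\le-\lambda_*|H|^2+|\beta||A||H|\le C|A|^2 .
\]
By \eqref{growth}, $\frac{\mathrm d}{\mathrm dt}W(F)=\Sigma(F):\mathsf L\le C(1+W(F))$ along the solution. Since also $\det F=1$, the claim follows.
\end{proof}

It follows that $F^0$ takes values in a fixed compact set $K\subset SL(3)$. The functions $A^0,F^0,L^0,\tau^0$ are bounded and Lipschitz in $x$, uniformly in $t$.

The next lemma is Eshelby's solution \cite{Esh}, written with a potential for the stress.

\begin{lemma}\label{lem:esh}
Let $F\in K$, $E=F\,B(0,r)$, and let $\tau$ be a matrix. There are Lipschitz fields $v,U$ and a bounded function $q$ with
\[
\one_E\tau=\nabla v+\curl U+q\I,\qquad\Div v=0,\qquad\nabla v=P(F)\tau\ \text{ in }E,
\]
and
\[
|v|+|U|\le\frac{C|\tau|r^3}{(r+|x|)^2},\qquad|\nabla v|+|\nabla U|+|q|\le C|\tau| .
\]
\end{lemma}

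\begin{proof}
By scaling we may take $r=1$. Put
\[
m=\one_E\tau,\qquad v=-\cK*m,\qquad q=\Delta^{-1}\Div\Div m,\qquad H=m-\nabla v-q\I .
\]
The formula for $\mathsf p$ shows that $\Div H=0$. Hence $H=\curl U$ with $U=(-\Delta)^{-1}\curl H$. Both $v$ and $U$ are convolutions of $m$ with kernels that are smooth away from $0$ and homogeneous of degree $-2$. This gives the first bound.

The fields $\nabla v,\nabla U,q$ are obtained from $\one_E$ by smooth even multipliers that are homogeneous of degree $0$. The substitution $x=Fy$ turns $E$ into the unit ball $B$, and such a multiplier $\mathsf n(\xi)$ into $\tilde{\mathsf n}(\xi)=\mathsf n(F^{-\top}\xi)$. Fourier inversion in polar coordinates gives the plane wave formula
\[
\tilde{\mathsf n}(D)\one_B(y)=\frac1{4\pi}\int_{\mathbb S^2}\tilde{\mathsf n}(\nu)\big(\one_{(-1,1)}-\delta_1-\delta_{-1}\big)(y\cdot\nu)\dd\nu .
\]
For $|y|<1$ this is the mean of $\tilde{\mathsf n}$ over $\mathbb S^2$. For $|y|>1$ it is bounded by $2\sup|\mathsf n|/|y|$. The remaining assertions follow.
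\end{proof}

\subsection{Many rough inclusions}
In this subsection time plays no role. Let $X\in H^1(\Omega)^3$ be admissible, with centers of mass $c_i:=\fint_{B_i}X\dd a$. Let $F$ and $\tau$ take constant values $F_i\in K$ and $\tau_i$ on each $B_i$, with $|\tau_i|\le C$.

\begin{proposition}\label{prop:rough}
Let $R'\ge\max\{1,8\max_K|F|\}$ and $\cG\subset\{1,\dots,N\}$. Assume that $|c_i-c_j|\ge R'r$ for all distinct $i,j\in\cG$. Then $\cP(X_\#\tau)=M+S$, where $\|M\|_{L^\infty}\le C$ and
\[
\|S\|^2+\|M\circ X-P(F)\tau\|_\Omega^2\le C\Big(\|\nabla X-F\|_\Omega^2+\phi R'^{-3}+r^3(N-\#\cG)\Big).
\]
\end{proposition}

\begin{proof}
Put $\ell=R'r$ and $e_i=\int_{B_i}|\nabla X-F_i|^2\dd a$, and let $\Theta$ be the expression in brackets on the right-hand side.

\emph{Step 1: bi-Lipschitz approximation.} Fix $i\in\cG$. The function $Y_i(y)=X(x_i+y)-c_i-F_iy$ has mean zero on $B(0,r)$. By Poincar\'e's inequality it has an extension in $H^1_0(B(0,2r))$ with $\|\nabla Y_i\|^2\le Ce_i$. Let $Y_i'$ be given by Lemma \ref{lem:trunc} with $\kappa=(2\max_K|F^{-1}|)^{-1}$, extended by zero, and set
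\[
\Psi_i(x):=x+Y_i'\big(F_i^{-1}(x-c_i)\big).
\]
The map $\Psi_i-\mathrm{id}$ is $\frac12$-Lipschitz and vanishes outside $B(c_i,\ell/4)$. Hence $\Psi_i$ is a bi-Lipschitz bijection of $\R^3$ that maps this ball onto itself. Its inverse $\Xi_i$ satisfies $|\nabla\Xi_i|\le C$ and $\|\nabla\Xi_i-\I\|^2\le Ce_i$.

Define
\[
E_i:=c_i+F_iB(0,r),\qquad X_i'(a):=\Psi_i\big(c_i+F_i(a-x_i)\big),\qquad\cN_i:=\{a\in B_i:X(a)\ne X_i'(a)\}.
\]
Then $X_i'(B_i)=\Psi_i(E_i)$ and $|\cN_i|\le Ce_i$. The set $\cN:=\bigcup_{i\in\cG}\cN_i\cup\bigcup_{i\notin\cG}B_i$ satisfies $|\cN|\le C\Theta$.

\emph{Step 2: replacing the source.} Let $m':=\sum_{i\in\cG}\one_{\Psi_i(E_i)}\tau_i$. Since $\det F_i=1$, the change of variables formula gives $X_\#\one_{B_i\setminus\cN_i}=\one_{X_i'(B_i\setminus\cN_i)}\det\nabla\Xi_i$. Thus
\[
\big|X_\#\one_{B_i\setminus\cN_i}-\one_{\Psi_i(E_i)}\big|\le\one_{X_i'(\cN_i)}+C|\nabla\Xi_i-\I| .
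\]
The right-hand side is supported in $\overline{B(c_i,\ell/4)}$, and its squared $L^2$ norm is at most $Ce_i$. These balls are disjoint. Since $X$ is admissible, we also have $\|X_\#(\one_\cN\tau)\|^2\le C|\cN|$. Hence
\begin{equation}\label{source}
\|X_\#\tau-m'\|^2\le C\Theta .
\end{equation}

\emph{Step 3: gluing the deformed Eshelby solutions.} Let $(v_i,U_i,q_i)$ be given by Lemma \ref{lem:esh} for $F_i,\tau_i$, translated by $c_i$. Choose $\zeta_i\in C_c^\infty(B(c_i,\ell/2))$ with $0\le\zeta_i\le1$, $\zeta_i=1$ on $B(c_i,\ell/4)$ and $|\nabla\zeta_i|\le C/\ell$. Set
\[
(\tilde v,\tilde U,\tilde q,M):=\sum_{i\in\cG}\zeta_i\,(v_i,U_i,q_i,\nabla v_i)\circ\Xi_i,\qquad
\mathsf e:=\sum_{i\in\cG}\big(|\nabla\Xi_i-\I|+R'^{-3}\one_{B(c_i,\ell/2)}\big).
\]
In each sum the terms have disjoint supports. Therefore $|M|\le C$, $\tr M=0$ and
\[
\|\mathsf e\|^2\le C\sum_{i\in\cG}\big(e_i+R'^{-6}\ell^3\big)\le C\Theta .
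\]
Where $\nabla\zeta_i\neq0$ we have $\Xi_i=\mathrm{id}$ and $|\nabla\zeta_i|(|v_i|+|U_i|)\le CR'^{-3}$. Also $\zeta_i\,\one_{E_i}\circ\Xi_i=\one_{\Psi_i(E_i)}$. The chain rule and Lemma \ref{lem:esh} now give
\[
|\nabla\tilde v-M|+|\Div\tilde v|+|m'-\nabla\tilde v-\curl\tilde U-\tilde q\I|\le C\mathsf e .
\]
Since $\cP(\curl\tilde U+\tilde q\I)=0$ and $\|\cP\nabla\tilde v-\nabla\tilde v\|=\|\Div\tilde v\|$, we obtain $\|\cP m'-M\|\le C\|\mathsf e\|$. Together with \eqref{source}, this bounds $S:=\cP(X_\#\tau)-M$.

Finally, let $i\in\cG$. For a.e.\ $a\in B_i\setminus\cN_i$ we have $X(a)\in\Psi_i(E_i)$, and so $M(X(a))=P(F_i)\tau_i$. Hence $\|M\circ X-P(F)\tau\|_\Omega^2\le C|\cN|\le C\Theta$.
\end{proof}

\section{Nonlinear estimates}\label{sec:nonlin}
Throughout this section, $(w,X,\cD,\mu)$ is a dissipative solution.

\subsection{Auxiliary lemmas}

\begin{lemma}\label{lem:energy}
Let $y(t,a):=\Phi_0(t,x_i)$ for $a\in B_i$. Then
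\begin{equation}\label{apriori}
\sup_t\|\nabla X\|_\Omega^2+\esssup_t\cD+\int_0^T\|\nabla w\|^2\dd t\le C\phi,\qquad\sup_t\|X-y\|_\Omega^2\le C\phi^{5/3}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{growth}, \eqref{coerc} and Young's inequality, \eqref{energy} implies
\[
\cE(t)+\frac{\lambda_*}2\int_0^t\|\nabla w\|^2\dd s\le C\phi+C\int_0^t\cE\dd s .
\]
Gronwall's lemma gives the first bound. It holds for every $t$ by weak lower semicontinuity.

Next, $|\partial_t(X-y)|\le k_0|X-y|+|w\circ X|$ and $|X-y|\le r\le\phi^{1/3}$ at $t=0$. Moreover, $\|w\circ X\|_\Omega\le\phi^{1/3}\|w\|_{L^6}\le C\phi^{1/3}\|\nabla w\|$. This gives the second bound.
\end{proof}

\begin{lemma}\label{lem:sep}
Let $\theta:=\mathrm e^{-k_0T}$ and $R\ge48\theta^{-2}$. For every $t\in[0,T]$ there is a set $\cG(t)$ of indices such that the centers $c_i(t)=\fint_{B_i}X(t,a)\dd a$ satisfy
\[
|c_i(t)-c_j(t)|\ge\tfrac18\theta Rr\quad\text{for distinct }i,j\in\cG(t),\qquad N-\#\cG(t)\le N\big(\eta(R)+CR^{-2}\big).
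\]
\end{lemma}

\begin{proof}
Put $\ell=Rr$, $w_\ell=w*\psi_\ell$ and $\Lambda(t,x)=\|\nabla w(t)\|_{L^2(B(x,2\ell))}$. By the Cauchy--Schwarz and Sobolev--Poincar\'e inequalities,
\begin{equation}\label{local}
\sup_{B(x,\ell)}|w_\ell-w_\ell(x)|\le C_1\ell^{-1/2}\Lambda(t,x),\qquad\|w-w_\ell(x)\|_{L^6(B(x,\ell))}\le C_1\Lambda(t,x).
\end{equation}
In this proof $C_1$ denotes absolute constants. Let $\sigma:=\theta^2/48$, and let $\gamma>0$ be a small number, fixed below in terms of $\theta$ and $T$.

\emph{Step 1: choice of markers.} The flow $\Phi_\ell$ of $u_0+w_\ell$ preserves volume. So, by \eqref{apriori}, the function $Q(z):=\int_0^T\Lambda(t,\Phi_\ell(t,z))^2\dd t$ satisfies
\[
\int_{\R^3}Q\dd z=C_1\ell^3\int_0^T\|\nabla w\|^2\dd t\le C\ell^3\phi .
\]
Let $\cI$ be the set of indices $i$ with $|x_i-x_j|\ge\ell$ for all $j\ne i$. The balls $B(x_i,\sigma\ell)$, $i\in\cI$, are disjoint. In each of them choose a point $z_i^0$ at which $Q$ does not exceed its mean over the ball. Then $\sum_{i\in\cI}Q(z_i^0)\le C\phi$. Hence the set $\cI':=\{i\in\cI:Q(z_i^0)\le\gamma r\ell^2\}$ satisfies
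\[
\#(\cI\setminus\cI')\le C\gamma^{-1}NR^{-2}.
\]
For $i\in\cI'$, the marker $z_i(t):=\Phi_\ell(t,z_i^0)$ satisfies
\begin{equation}\label{marker}
\int_0^T\Lambda(t,z_i(t))\dd t\le(T\gamma r)^{1/2}\ell .
\end{equation}

\emph{Step 2: the markers stay apart.} For distinct $i,j\in\cI'$ let $s(t)=\min\{|z_i-z_j|,\ell\}$. Then $s(0)\ge\ell/2$, and \eqref{local} gives $s'\ge-k_0s-C_1\ell^{-1/2}\Lambda(t,z_i)$. By \eqref{marker} and $r\le\ell$,
\[
s(t)\ge\tfrac12\theta\ell-C_1(T\gamma)^{1/2}\ell\ge\tfrac14\theta\ell
\]
if $\gamma$ is small enough.

\emph{Step 3: the particles stay near their markers.} For $i\in\cI'$ let $s_i(t)=\fint_{B_i}\min\{|X-z_i|,\ell\}\dd a$. Then $s_i(0)\le r+\sigma\ell\le2\sigma\ell$. H\"older's inequality, the admissibility of $X$ and \eqref{local} give
\[
s_i'\le k_0s_i+\fint_{B_i}\one_{\{|X-z_i|<\ell\}}|w\circ X-w_\ell(z_i)|\dd a\le k_0s_i+C_1r^{-1/2}\Lambda(t,z_i).
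\]
By \eqref{marker}, $s_i(t)\le\theta^{-1}\big(2\sigma+C_1(T\gamma)^{1/2}\big)\ell$.

Let $\cG(t)$ consist of those $i\in\cI'$ with $\fint_{B_i}|\nabla X(t)|^2\dd a\le\gamma R^2$. By \eqref{apriori}, $\#(\cI'\setminus\cG(t))\le C\gamma^{-1}NR^{-2}$. For $i\in\cG(t)$, Poincar\'e's inequality yields
\[
\min\{|c_i-z_i|,\ell\}\le s_i+\fint_{B_i}|X-c_i|\dd a\le\Big(\frac\theta{24}+C_1\theta^{-1}(T\gamma)^{1/2}+C_1\gamma^{1/2}\Big)\ell\le\frac\theta{16}\ell
\]
if $\gamma$ is small enough. Combining this with Step 2 proves the lemma.
\end{proof}

\subsection{Relative energy estimate}

\begin{proof}[Proof of Theorem \ref{thm:micro}]
In integrals over $\Omega$, Eulerian fields are understood to be composed with $X$. Put
\begin{gather*}
Z:=\nabla X-F,\qquad Z_1:=D^2W(F)[Z]\,F^\top,\qquad Z_2:=DW(F)Z^\top,\\
\cH:=\int_\Omega W(\nabla X|F)\dd a+\cD .
\end{gather*}
Since $F$ takes values in $K$, we have $|Z_1|+|Z_2|\le C|Z|$. By \eqref{growth}, $\cH$ is comparable to $\|Z\|_\Omega^2+\cD$. Moreover,
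\begin{equation}\label{taylor}
\Sigma(\nabla X)=\Sigma(F)+Z_1+Z_2+\Sigma(\nabla X|F).
\end{equation}

\emph{Step 1: the comparison field.} We have $\nabla V=-\cP(X_\#\tau)$, that is,
\begin{equation}\label{Veq}
\langle\nabla V,\nabla v\rangle+\int_\Omega\tau:\nabla v\dd a=0\qquad\text{for all }v\in\cV .
\end{equation}
Since $\eta\le1$, restricting the infimum in the definition of $\eps$ to $R\ge R_*$, for a fixed constant $R_*$, changes $\eps$ by at most a constant factor. So we can choose $R$ with $\eta(R)+R^{-2}\le C\eps$ for which both Lemma \ref{lem:sep} and Proposition \ref{prop:rough}, with $R'=\theta R/8$, apply. At each time we obtain $\nabla V=-M-S$ with $|M|\le C$ and
\[
\|S\|^2+\|M\circ X-P(F)\tau\|_\Omega^2\le C(\cH+\phi\eps).
\]
Define
\[
h:=w-V,\qquad e:=(\nabla u_0+\nabla V)\circ X-L,\qquad Y:=\nabla u\circ X-L=\nabla h\circ X+e .
\]
By \eqref{law},
\[
e=(\nabla u_0\circ X-A)-(M\circ X-P(F)\tau)-S\circ X .
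\]
The first term is bounded by $C|X-y|$. With \eqref{apriori} we find
\begin{equation}\label{small}
\|S\|^2+\|e\|_\Omega^2\le C(\cH+\phi\eps).
\end{equation}

\emph{Step 2: the equation for $h$.} Let $g:=X_\#\Sigma(\nabla X|F)+\mu$, so that $\|g\|_\cM\le c_0\cH$. Subtract \eqref{Veq} from \eqref{weak}, and use \eqref{taylor} and $\tau=\Sigma(F)+\beta L^s$. For a.e.\ $t$ this gives
\begin{equation}\label{heq}
\langle\nabla h,\nabla v\rangle+\int_\Omega(\beta Y^s+Z_1+Z_2):\nabla v\dd a+g[v]=0
\end{equation}
for all $v\in C^\infty_{c,\sigma}$. Hence $g$ extends to $\cV$, with
\[
\|g\|_{\cV'}\le C\big(\|\nabla h\|+\|e\|_\Omega+\|Z\|_\Omega\big),
\]
and \eqref{heq} holds for all $v\in\cV$. By Lemma \ref{lem:bourgain},
\begin{equation}\label{gV}
|g[V]|\le C\cH+C\big(\|\nabla h\|+\|e\|_\Omega+\|Z\|_\Omega\big)\|S\| .
\end{equation}

\emph{Step 3: evolution of $\cH$.} By Definition \ref{def:sol}(i) and \eqref{chain}, $\nabla X$ is absolutely continuous in time with values in $L^1(\Omega)$, and $\partial_t\nabla X=(\nabla u\circ X)\nabla X$. Since $\partial_tF=LF$, we get
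\[
\frac{\mathrm d}{\mathrm dt}\int_\Omega\big(W(F)+DW(F):Z\big)\dd a=\int_\Omega\big(L:Z_1+\nabla u:(\Sigma(F)+Z_2)\big)\dd a .
\]
The integral on the left equals $\cE-\cH$, and its initial value is $\phi W(\I)$. We subtract this identity from \eqref{energy} and use \eqref{taylor} and \eqref{growth}. For a.e.\ $t$ we obtain $\cH(t)\le\int_0^t(J+c_0k_0\cH)\dd s$, where
\[
J:=-\|\nabla w\|^2-\int_\Omega(\tau+\beta Y^s):\nabla w\dd a+\int_\Omega\big((\nabla u_0-L):Z_1-\nabla w:Z_2\big)\dd a .
\]
By \eqref{Veq} with $v=w$, the first two terms of $J$ equal
\[
-\langle\nabla h,\nabla w\rangle-\beta\int_\Omega Y^s:\nabla w\dd a .
\]
Here we write $w=h+V$ and use \eqref{heq} with $v=V$. This yields
\[
J=-\|\nabla h\|^2-\beta\int_\Omega Y^s:\nabla h\dd a+\int_\Omega\big(e:Z_1-\nabla h:Z_2\big)\dd a+g[V].
\]
Now insert $Y=\nabla h\circ X+e$. By \eqref{coerc}, \eqref{gV}, Young's inequality and \eqref{small},
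\[
J\le-\frac{\lambda_*}2\|\nabla h\|^2+C\big(\cH+\|e\|_\Omega^2+\|S\|^2\big)\le-\frac{\lambda_*}2\|\nabla h\|^2+C(\cH+\phi\eps).
\]
Gronwall's lemma gives
\[
\esssup_t\cH+\int_0^T\|\nabla h\|^2\dd t\le C\phi\eps .
\]
Since $\|Y\|_\Omega\le\|\nabla h\|+\|e\|_\Omega$, the theorem follows from \eqref{small}.
\end{proof}

\subsection{Passage to the effective system}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\frac1N\sum_i\delta_{x_i}\otimes\pi_i$ be an optimal coupling for $d$. Define a probability measure on $\Omega\times\R^3$ by
\[
\Pi(\mathrm da,\mathrm dx):=\phi^{-1}\sum_i\one_{B_i}(a)\dd a\;\pi_i(\mathrm dx).
\]
Its marginals are $\phi^{-1}\one_\Omega\dd a$ and $\rho_0\dd x$, and $\int|a-x|\dd\Pi\le r+d$.

\emph{Step 1: velocities.} By \eqref{heq}, $w-V=\cK*m$ with $m=X_\#(\beta Y^s+Z_1+Z_2)+g$. Here
\[
\|m\|_\cM\le C\phi^{1/2}\big(\|Y\|_\Omega+\|Z\|_\Omega\big)+c_0\cH .
\]
Since $\eps\le3$, Theorem \ref{thm:micro} and \eqref{kernel} give
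\begin{equation}\label{s1}
\|w-V\|_{L^2(0,T;L^1(B(0,b)))}\le C\phi\,\eps^{1/2}.
\end{equation}

Let $w_1:=\phi\,\cK*\big(\Phi_0(t)_\#(\rho_0\tau^0)\big)$. Then
\[
V-w_1=\phi\int\Big(\cK(\cdot-X(t,a))\tau(t,a)-\cK(\cdot-\Phi_0(t,x))\tau^0(t,x)\Big)\dd\Pi .
\]
For $a\in B_i$ we have $|\tau(t,a)-\tau^0(t,x)|\le C|x_i-x|$ and
\[
|X(t,a)-\Phi_0(t,x)|\le|X-y|(t,a)+C|x_i-x| .
\]
Thus \eqref{kernel}, Jensen's inequality and \eqref{apriori} give
\begin{equation}\label{s2}
\sup_t\|V-w_1\|_{L^1(B(0,b))}\le C\phi\,\omega(\phi^{1/3}+d).
\end{equation}
By \eqref{expansion} in Appendix \ref{app:macro}, $\sup_t\|\bar w-w_1\|_{L^1(B(0,b))}\le C\phi^2\le C\Delta_N$. Together with \eqref{s1} and \eqref{s2}, this proves \eqref{mainvel}.

\emph{Step 2: trajectories.} We use the logarithmic estimate of Crippa and De Lellis \cite{CDL}. Let $w^*$ be the Hardy--Littlewood maximal function of $|\nabla w|$. Then $\|w^*\|\le C\|\nabla w\|$, and for $x,x'$ outside a null set,
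\[
|w(x)-w(x')|\le C|x-x'|\big(w^*(x)+w^*(x')\big).
\]
Put $\delta=\Delta_N+d+r$, and abbreviate $X=X(t,a)$ and $\bar\Phi=\bar\Phi(t,x)$. Both marginals of $\Pi$ are absolutely continuous. Hence, for $\Pi$-a.e.\ $(a,x)$ and a.e.\ $t$,
\[
\frac{\mathrm d}{\mathrm dt}\log\Big(1+\frac{|X-\bar\Phi|}\delta\Big)\le k_0+Cw^*(X)+Cw^*(\bar\Phi)+\frac{|u-\bar u|(\bar\Phi)}\delta .
\]
Choose $b$ such that $B(0,b)$ contains the support of $\rho(t)$ for all $t$. Then the $\Pi$-integral of the right-hand side is at most
\[
k_0+C\phi^{-1/2}\|\nabla w\|+C\delta^{-1}\|u-\bar u\|_{L^1(B(0,b))}.
\]
By \eqref{apriori} and \eqref{mainvel}, its integral over $(0,T)$ is bounded by $C$. At $t=0$ we have $\int\log(1+|a-x|/\delta)\dd\Pi\le1$. Finally, $|\bar\Phi(t,a)-\bar\Phi(t,x)|\le C|a-x|$, and $s\mapsto\log(1+s)$ is subadditive. This proves \eqref{maintraj}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:random}]
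Each draw is rejected with probability at most $8\phi\|\rho_0\|_{L^\infty}\le\frac12$. So the density of $x_i$, conditional on the earlier points, is at most $2\rho_0$. It follows that $\mathbb E\,\eta(R)\le C\phi R^3$. The choice $R=\phi^{-1/5}$ gives $\mathbb E\,\eps\le C\phi^{2/5}$.

The first draws for $x_1,\dots,x_N$ form an independent sample from $\rho_0$. The expected $1$-Wasserstein distance of its empirical measure from $\rho_0$ is at most $CN^{-1/3}$, see \cite{FG}. On average a fraction at most $C\phi$ of these draws is rejected, and $\rho_0$ has compact support. Hence $\mathbb E\,d\le C(\phi+N^{-1/3})$. The claim follows from Jensen's inequality, the subadditivity of $\omega$, and $\omega(C\phi^{1/3})\le C\phi^{1/5}$.
\end{proof}

\appendix

\section{Existence of dissipative solutions}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
\emph{Step 1: regularization.} Let $J_nv:=v*\psi_{1/n}$. For $X\in\prod_iC^1(\overline{B_i})^3$ we look for $w\in\cV$ with
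\begin{equation}\label{reg}
\langle\nabla w,\nabla v\rangle+\int_\Omega\big(\Sigma(\nabla X)+\beta\nabla^s(u_0+J_nw)\circ X\big):\nabla J_nv\circ X\dd a=0
\end{equation}
for all $v\in\cV$. The operator $J_n$ is a contraction on $\cV$ and maps $\cV$ boundedly into $C^3_b$. So the bilinear form in \eqref{reg} depends Lipschitz continuously on $X$. By \eqref{coerc}, it is $\lambda_*$-coercive if $X$ is admissible. Hence it is $\lambda_*/2$-coercive on a uniform neighborhood of the set of admissible maps.

On bounded subsets of this neighborhood, the solution $w=w(t,X)$ is Lipschitz in $X$ and continuous in $t$. The same is true of $(u_0+J_nw)\circ X$, with values in $\prod_iC^1(\overline{B_i})^3$. The Picard--Lindel\"of theorem gives a local solution $(w_n,X_n)$ of
\[
\partial_tX_n=(u_0+J_nw_n)\circ X_n,\qquad X_n(0)=\mathrm{id}.
\]
As a restriction of a volume preserving flow, $X_n(t)$ is admissible, and $\chi_n:=X_{n\#}1$ is an indicator function. Taking $v=w_n$ in \eqref{reg} gives
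\begin{multline}\label{regen}
\frac{\mathrm d}{\mathrm dt}\int_\Omega W(\nabla X_n)\dd a+\|\nabla w_n\|^2+\beta\int\chi_n\nabla^s(u_0+J_nw_n):\nabla J_nw_n\dd x\\
=\int_\Omega\Sigma(\nabla X_n):\nabla u_0\circ X_n\dd a .
\end{multline}
As in Lemma \ref{lem:energy}, $w_n$ is bounded in $L^2(\cV)$ and $X_n$ in $L^\infty(H^1)\cap H^1(L^2)$, uniformly in $n$. For fixed $n$ this bounds $X_n$ in $C^1$, so the solution exists on $[0,T]$.

\emph{Step 2: the limit motion.} Along a subsequence, $w_n$ and $J_nw_n$ converge weakly in $L^2(0,T;\cV)$ to the same limit $w$. By the Aubin--Lions lemma we may assume that $X_n\to X$ in $C([0,T];L^2)$, almost everywhere, and weakly-$*$ in $L^\infty(0,T;H^1)$. Then $X(t)$ is admissible, and $\chi_n(t)\rightharpoonup\chi(t):=X(t)_\#1$.

We claim that $(J_nw_n)\circ X_n\rightharpoonup w\circ X$ in $L^2((0,T)\times\Omega)$. By admissibility, convolving $J_nw_n$ and $w$ with $\psi_\ell$ changes both sides by $O(\ell)$ in $L^2$, uniformly in $n$. For fixed $\ell$, the convolved fields are bounded in $L^2(0,T;W^{1,\infty})$. So $X_n$ may be replaced by $X$, and weak convergence applies. This proves the claim, and hence Definition \ref{def:sol}(i).

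It follows that $\partial_t\chi+u\cdot\nabla\chi=0$ and $\chi(0)=\one_\Omega$. The field $u$ is divergence free, belongs to $L^1(0,T;W^{1,1}_{\rm loc})$, and satisfies $|u|/(1+|x|)\in L^1(0,T;L^1+L^\infty)$. By DiPerna and Lions \cite{DL}, bounded solutions of this transport equation are renormalized and unique. Therefore $\chi^2=\chi$. Then $\|\chi_n\|^2=\phi=\|\chi\|^2$, so $\chi_n\to\chi$ in $L^2((0,T)\times\R^3)$.

\emph{Step 3: the defects.} Along a further subsequence, let $\cD$ be the weak-$*$ limit of $\int_\Omega W(\nabla X_n|\nabla X)\dd a$ in $L^\infty(0,T)$. Let $\mu$ be the weak-$*$ limit of $X_{n\#}\Sigma(\nabla X_n|\nabla X)$ in the dual of $L^1(0,T;C_0(\R^3))$. By \eqref{growth}, $\|\mu(t)\|_\cM\le c_0\cD(t)$ for a.e.\ $t$. Moreover, $\int_\Omega W(\nabla X_n)\dd a\to\cE$ weakly-$*$. Write
\[
\Sigma(\nabla X_n)=\Sigma(\nabla X)+D\Sigma(\nabla X)[\nabla X_n-\nabla X]+\Sigma(\nabla X_n|\nabla X).
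\]
Since $D\Sigma(\nabla X)\in L^2$, the middle term tends to zero when tested against a bounded sequence that converges almost everywhere. Together with the strong convergence of $\chi_n$, this lets us pass to the limit in \eqref{reg} and obtain \eqref{weak}.

The same decomposition applies to the right-hand side of \eqref{regen}. There the last term contributes at most $c_0k_0\cD$ in the limit. On the left-hand side,
\[
\|\nabla w_n\|^2+\beta\int\chi_n|\nabla^sJ_nw_n|^2\dd x\ge\int(2+\beta\chi_n)|\nabla^sJ_nw_n|^2\dd x .
\]
The time integral of the last expression is lower semicontinuous, because $2+\beta\chi_n\ge2\lambda_*$ is bounded and converges in measure. The term containing $\chi_n\nabla^su_0$ converges. We integrate \eqref{regen} over $(0,t)$, test with a nonnegative function of $t$, and let $n\to\infty$. This gives \eqref{energy}.
\end{proof}

\section{Solvability of the effective system}\label{app:macro}

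\begin{proof}[Proof of Proposition \ref{prop:macro}]
Let $\mathcal B$ be the set of $w\in C([0,T];\cV)$ with
\[
\sup_t\big(\|\nabla w\|+\|\nabla w\|_{C^{1,1/2}}\big)\le1 .
\]
It is complete for the norm $\|w\|_*:=\sup_t(\|\nabla w\|+\|\nabla w\|_{C^{1/2}})$, which controls $\sup_t\|w\|_{C^{1,1/2}}$.

For $w\in\mathcal B$, solve the two transport equations in \eqref{macro} with velocity $u_0+w$ by characteristics. By Lemma \ref{lem:law}, $\bar F$ stays in a fixed compact subset of $SL(3)$. The flow and its inverse have gradients bounded in $C^{1,1/2}$. Hence $\rho$ and $\bar F$ are bounded in $C^{1,1/2}$, and $\rho$ is supported in a fixed ball. The same bound and the same support property hold for
\[
m[w]:=\rho\,\mathsf T\big(\bar F,\nabla(u_0+w)\big).
\]

Let $w,w'\in\mathcal B$. The differences $\rho-\rho'$ and $\bar F-\bar F'$ solve transport equations with Lipschitz velocity and zero initial data. Their sources are bounded in $C^{1/2}$ by $C(\|w-w'\|_*+\|\bar F-\bar F'\|_{C^{1/2}})$. Gronwall's lemma gives
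\begin{equation}\label{lip}
\sup_t\|m[w]-m[w']\|_{C^{1/2}}\le C\|w-w'\|_* .
\end{equation}

By the Schauder estimates, $\cP$ maps $C^{k,1/2}$ functions supported in a fixed ball boundedly into $L^2\cap C^{k,1/2}$, for $k=0,1$. So, for $\phi\le\phi_0$, the map $w\mapsto\phi\,\cK*m[w]$ is a contraction of $\mathcal B$ into itself. Its fixed point $\bar w$ is the required solution, and $\|\bar w\|_*\le C\phi$.

Finally, $m[0]=\Phi_0(t)_\#(\rho_0\tau^0)$. Hence \eqref{lip} and \eqref{kernel} give
\begin{equation}\label{expansion}
\sup_t\big\|\bar w-\phi\,\cK*\big(\Phi_0(t)_\#(\rho_0\tau^0)\big)\big\|_{L^1(B(0,b))}\le C\phi^2 ,
\end{equation}
which is the estimate used in the proof of Theorem \ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AF} E.~Acerbi, N.~Fusco, An approximation lemma for $W^{1,p}$ functions, in: \emph{Material Instabilities in Continuum Mechanics}, Oxford Univ.\ Press, 1988.
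\bibitem{AP} R.~Avazmohammadi, P.~Ponte Casta\~neda, The rheology of non-dilute dispersions of highly deformable viscoelastic particles in Newtonian fluids, \emph{J.\ Fluid Mech.} 763 (2015).
\bibitem{BKS} B.~Bene\v sov\'a, M.~Kampschulte, S.~Schwarzacher, A variational approach to hyperbolic evolutions and fluid-structure interactions, \emph{J.\ Eur.\ Math.\ Soc.} 26 (2024).
\bibitem{Bou} J.~Bourgain, Some consequences of Pisier's approach to interpolation, \emph{Israel J.\ Math.} 77 (1992), 165--185.
\bibitem{CH} J.~Casado-D\'iaz, A.~R.~Hormigo-Molina, Memory effects in the homogenization of a viscous fluid containing small elastic particles, arXiv:2610.23819.
\bibitem{CS} D.~Coutand, S.~Shkoller, The interaction between quasilinear elastodynamics and the Navier--Stokes equations, \emph{Arch.\ Ration.\ Mech.\ Anal.} 179 (2006).
\bibitem{CDL} G.~Crippa, C.~De Lellis, Estimates and regularity results for the DiPerna--Lions flow, \emph{J.\ Reine Angew.\ Math.} 616 (2008).
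\bibitem{Daf} C.~M.~Dafermos, The second law of thermodynamics and stability, \emph{Arch.\ Ration.\ Mech.\ Anal.} 70 (1979).
\bibitem{DMS} L.~Diening, J.~M\'alek, M.~Steinhauer, On Lipschitz truncations of Sobolev functions (with variable exponent) and their selected applications, \emph{ESAIM Control Optim.\ Calc.\ Var.} 14 (2008), 211--232.
\bibitem{DL} R.~J.~DiPerna, P.-L.~Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent.\ Math.} 98 (1989).
\bibitem{Due} M.~Duerinckx, Semi-dilute rheology of particle suspensions: derivation of Doi-type models, arXiv:2302.01466.
\bibitem{DG} M.~Duerinckx, A.~Gloria, \emph{On Einstein's Effective Viscosity Formula}, Mem.\ Eur.\ Math.\ Soc.\ 7, 2023.
\bibitem{Ein} A.~Einstein, Eine neue Bestimmung der Molek\"uldimensionen, \emph{Ann.\ Phys.} 19 (1906).
\bibitem{Esh} J.~D.~Eshelby, The determination of the elastic field of an ellipsoidal inclusion, and related problems, \emph{Proc.\ Roy.\ Soc.\ London A} 241 (1957).
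\bibitem{FH} J.~Fischer, S.~Hensel, Weak--strong uniqueness for the Navier--Stokes equation for two fluids with surface tension, \emph{Arch.\ Ration.\ Mech.\ Anal.} 236 (2020).
\bibitem{FG} N.~Fournier, A.~Guillin, On the rate of convergence in Wasserstein distance of the empirical measure, \emph{Probab.\ Theory Related Fields} 162 (2015).
\bibitem{FJM} G.~Friesecke, R.~D.~James, S.~M\"uller, A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity, \emph{Comm.\ Pure Appl.\ Math.} 55 (2002).
\bibitem{FS} H.~Fr\"ohlich, R.~Sack, Theory of the rheological properties of dispersions, \emph{Proc.\ Roy.\ Soc.\ London A} 185 (1946).
\bibitem{GHP} T.~Gao, H.~H.~Hu, P.~Ponte Casta\~neda, Rheology of a suspension of elastic particles in a viscous shear flow, \emph{J.\ Fluid Mech.} 687 (2011).
\bibitem{GVH} D.~G\'erard-Varet, R.~M.~H\"ofer, Mild assumptions for the derivation of Einstein's effective viscosity formula, \emph{Comm.\ Partial Differential Equations} 46 (2021).
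\bibitem{GM} J.~D.~Goddard, C.~Miller, Nonlinear effects in the rheology of dilute suspensions, \emph{J.\ Fluid Mech.} 28 (1967).
\bibitem{HM} B.~M.~Haines, A.~L.~Mazzucato, A proof of Einstein's effective viscosity for a dilute suspension of spheres, \emph{SIAM J.\ Math.\ Anal.} 44 (2012).
\bibitem{HW} M.~Hillairet, D.~Wu, Effective viscosity of a polydispersed suspension, \emph{J.\ Math.\ Pures Appl.} 138 (2020).
\bibitem{HLM} R.~M.~H\"ofer, M.~Leocata, A.~Mecherbet, Derivation of the viscoelastic stress in Stokes flows induced by non-spherical Brownian rigid particles through homogenization, arXiv:2202.09317.
\bibitem{HS} R.~M.~H\"ofer, R.~Schubert, The influence of Einstein's effective viscosity on sedimentation at very small particle volume fraction, \emph{Ann.\ Inst.\ H.\ Poincar\'e C} 38 (2021).
\bibitem{Kal} M.~Kalousek, On dissipative solutions to a system arising in viscoelasticity, arXiv:1903.03635.
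\bibitem{NS} B.~Niethammer, R.~Schubert, A local version of Einstein's formula for the effective viscosity of suspensions, \emph{SIAM J.\ Math.\ Anal.} 52 (2020).
\bibitem{Pan} A.~Panchenko, G-convergence and homogenization of viscoelastic flows, arXiv:0706.1088.
\bibitem{Ros} R.~Roscoe, On the rheology of a suspension of viscoelastic spheres in a viscous liquid, \emph{J.\ Fluid Mech.} 28 (1967), 273--293.
\bibitem{SSN} P.~K.~Sanagavarapu, G.~Subramanian, P.~R.~Nott, Shape dynamics and rheology of dilute suspensions of elastic and viscoelastic particles, \emph{J.\ Fluid Mech.} 949 (2022), A22.
\bibitem{SP} E.~Sanchez-Palencia, \emph{Non-Homogeneous Media and Vibration Theory}, Lecture Notes in Physics 127, Springer, 1980.
\bibitem{Ste} E.~M.~Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton Univ.\ Press, 1970.
\end{thebibliography}

\end{document}
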